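# Parity decision trees of subpolynomial depth for Fourier-sparse Boolean functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Boolean function with Fourier sparsity $k$ has a parity decision tree of depth $2^{O((\log k)^{2/3})}=k^{o(1)}$. The best previous bound was $O(\sqrt k)$. Consequently, an XOR function whose communication matrix has rank $r$ has deterministic communication complexity $r^{o(1)}$.

## 1. Introduction

Write a function $g:\mathbb F_2^n\to\mathbb R$ as $g=\sum_a\hat g(a)\chi_a$, where $\chi_a(x)=(-1)^{a\cdot x}$. We call $g$ *$k$-sparse* if at most $k$ coefficients are nonzero. Its *spectral norm* is $\|g\|=\sum_a|\hat g(a)|$. For $f:\mathbb F_2^n\to\{\pm1\}$, let $\mathrm{PDT}(f)$ be the least depth of a decision tree that computes $f$ by querying parities. Logarithms are to base 2, and all implied constants are absolute.

The rank of the matrix $(f(x+y))_{x,y}$ equals the number $k$ of nonzero Fourier coefficients of $f$ [BC]. Its deterministic communication complexity is at most $2\,\mathrm{PDT}(f)$. The log-rank conjecture for XOR functions is equivalent to the bound $\mathrm{PDT}(f)\le(\log k)^{O(1)}$ [HHL].

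### Previous results

- Tsang, Wong, Xie and Zhang [TWXZ], improving on Shpilka, Tal and Volk [STV], proved $\mathrm{PDT}(f)=O(\sqrt k)$. This is still the best bound in terms of $k$ recorded in [Tar] and [Zha], from July and November 2026.
- Mande and Sanyal [MS] reproved that bound by showing that $O(\sqrt k)$ randomly sampled parities reduce the sparsity by a constant factor. They showed that a "folding" conjecture would give $k^{1/4+o(1)}$.
- Hatami, Hosseini, Lovett and Ostuni [HHLO] refuted the folding conjecture. Tarannikov [Tar] gave functions for which every single parity folds only $O(\sqrt k)$ pairs of characters.
- Zhang [Zha] proved $\mathrm{PDT}(f)=O(4^d\log\|f\|)$ for functions of $\mathbb F_2$-degree $d\ge2$. This does not improve the general bound, since $d$ can be as large as $\log k$.
- For arbitrary Boolean matrices of rank $r$, the best communication bound is $O(\sqrt r)$, due to Sudakov and Tomon [ST], following Lovett [Lov].

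### New results

**Theorem 1.** *Let $k\ge4$, and let $f:\mathbb F_2^n\to\{\pm1\}$ be $k$-sparse with Fourier support $S$.*

*(a) There is a subspace $W$ of dimension at most $2^{O((\log k)^{2/3})}$ such that $f$ is constant on a coset of $W^\perp$ and $S$ meets at most $(|S|+1)/2$ cosets of $W$.*

*(b) $\mathrm{PDT}(f)\le 2^{O((\log k)^{2/3})}$.*

Part (a) replaces the $O(\sqrt k)$ parities of [MS] by $k^{o(1)}$ suitably chosen ones. Part (b) has the following immediate consequence.

**Corollary 2.** *An XOR function whose communication matrix has rank $r\ge2$ has deterministic communication complexity at most $2^{O((\log r)^{2/3})}$.*

We do not obtain the conjectured polylogarithmic bound, and we make no claim about general matrices.

Theorem 1 follows from a statement about real-valued functions. For a subspace $W$, let $\|g\|_W$ be the largest spectral norm of a restriction of $g$ to a coset of $W^\perp$.

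**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $k\ge4$ and $\Delta=2^{C(\log k)^{2/3}}$. If $g:\mathbb F_2^n\to\mathbb R$ is $k$-sparse and $\|g^2\|\le\|g\|^2/\Delta$, then some subspace $W$ with $\dim W\le\Delta$ satisfies $\|g\|_W\le\|g\|/2$.*

### Outline and credits

Normalize $\|g\|=1$. Draw $m$ independent characters from the distribution $|\hat g|$ and reveal only their sum. Attaching the signs of $\hat g$ to the conditional distribution of one summand gives a random function $F$ with $\mathbb E F=g$, and $\|F^2\|$ is still small.

Sections 4 and 5 show that, modulo a subspace of small dimension, $F$ behaves like a polynomial of degree about $(\log k)^{1/3}$ in formal variables. Section 3 shows that squaring such a polynomial cannot cause almost complete cancellation. Hence $F$ itself must cancel modulo that subspace. Section 6 averages over $F$ to obtain the same conclusion for $g$.

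Several ideas come from earlier work:

- Sampling the Fourier support and exploiting the cancellation in $f^2=1$ is the approach of [MS].
- The reduction in Section 2 follows [STV, TWXZ].
- Conditioning on sums is standard in entropic additive combinatorics [Tao, GGMT], and conditioning to obtain near-independence is familiar from correlation rounding [RT].
- Bounding dimension by isoperimetry in the cube comes from lower bounds for two-query linear locally decodable codes [GKST].
- Lower bounds for the coefficient norm of a product that are independent of the number of variables are due to Enflo; see [BBEM]. We prove the quantitative version that we need.

Beyond standard facts about entropy and the Cauchy distribution, the only result used without proof is the edge-isoperimetric inequality for the cube.

## 2. Preliminaries, and Theorem 1 from Theorem 3

Throughout, $G=\mathbb F_2^n$, $k\ge4$ and $\ell=\log k$. The spectral norm is submultiplicative.

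The characters of $W^\perp$ are indexed by the cosets $D\in G/W$. The restriction $y\mapsto g(x+y)$ to $y\in W^\perp$ has coefficient $\sum_{a\in D}\hat g(a)\chi_a(x)$ at $D$. Put

$$\|g\|_{W,x}=\sum_{D\in G/W}\Big|\sum_{a\in D}\hat g(a)\chi_a(x)\Big| ,$$

so that $\|g\|_W=\max_x\|g\|_{W,x}$. These are seminorms bounded by $\|g\|$. Restriction never increases sparsity. A Boolean $k$-sparse function satisfies $1\le\|f\|\le\sqrt k$ by Parseval's identity.

We use Pinsker's inequality in the following averaged form. If $A,Z,Z'$ are discrete random variables and $Z$ is a function of $Z'$, then

$$\mathbb E\,\big\|\mathrm{law}(A\mid Z')-\mathrm{law}(A\mid Z)\big\|_1\le\sqrt{2\big(H(A\mid Z)-H(A\mid Z')\big)}. \tag{1}$$

**Lemma 2.1** ([STV]). *A Boolean function $f$ is constant on an affine subspace of codimension at most $\|f\|^2+1$.*

*Proof.* Suppose $f$ has at least two nonzero coefficients. Let $|\hat f(a)|\ge|\hat f(b)|$ be the two largest. By Parseval, $|\hat f(a)|\ge1/\|f\|$. After translating $f$, we may assume $\hat f(a)\hat f(b)>0$.

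The coefficient of $f^2=1$ at $a+b$ is zero. So the pairs $\{u,v\}$ with $u+v=a+b$ and $\hat f(u)\hat f(v)<0$ satisfy $\sum|\hat f(u)\hat f(v)|\ge|\hat f(a)\hat f(b)|$. These pairs avoid $a$ and $b$, so their coefficients are at most $|\hat f(b)|$ in absolute value. Hence $\sum\min(|\hat f(u)|,|\hat f(v)|)\ge|\hat f(a)|$.

Restricting to $(a+b)\cdot x=0$ therefore lowers the spectral norm by at least $2/\|f\|$. After at most $\|f\|^2/2$ such steps the function is a signed character, and one more restriction makes it constant. ∎

*Proof of Theorem 1, assuming Theorem 3.* (a) Every restriction $f'$ of $f$ to an affine subspace is $k$-sparse and has $\|f'^2\|=1$. While $\|f'\|^2\ge\Delta$, Theorem 3 halves $\|f'\|$ at the cost of codimension at most $\Delta$. This happens at most $\ell$ times. Lemma 2.1 then shows that $f$ is constant on some $x+W^\perp$ with

$$\dim W\le t:=(\ell+1)\Delta+1.$$

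On this coset, the sum $\sum_{a\in D}\hat f(a)\chi_a(x)$ is $\pm1$ for $D=W$ and zero for every other $D$. So $W$ meets $S$, and every other coset that meets $S$ contains at least two elements of $S$. This proves (a).

(b) Query a basis of $W$. Whatever the answers, the sparsity $s$ is replaced by a sparsity $s'$ with $s'-1\le(s-1)/2$. After $\lceil\ell\rceil$ rounds the sparsity is 1, and one more query suffices. The depth is at most $\lceil\ell\rceil t+1=2^{O(\ell^{2/3})}$. ∎

## 3. Squares of low-degree polynomials

For a real polynomial or array $P$, let $|P|_1$ be the sum of the absolute values of its coefficients.

**Proposition 3.1.** *For integers $c\ge1$ and $k\ge4$ there is $\lambda=\lambda(c,k)\in(0,1]$, with*

$$\log(1/\lambda)=O(c^2+c\log\log k),$$

*such that every real polynomial $P$ of degree at most $c$ with at most $k$ monomials satisfies $|P^2|_1\ge\lambda|P|_1^2$.*

We first treat a bounded number of variables, then reduce to that case by a random substitution. Put $M=2c^24^c$. Below, $T$ ranges over the $c$-subsets of $[M]$, $U$ ranges over the $2c$-subsets, and $y^T=\prod_{i\in T}y_i$.

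**Lemma 3.2.** *Let $q_T$ be real numbers with $|q_T|\ge1$ for all $T$, and put $r_U=\sum_{T\subset U}q_Tq_{U\setminus T}$. Then $\max_U|r_U|\ge M^{-c}/2$.*

*Proof.* Minimize $\Phi(y)=\sum_Tq_T^2y^T$ over positive vectors $y$ with $\prod_iy_i=1$. The minimum is attained, because the product of the $c$ largest coordinates is at least $(\max_iy_i)^{1-(c-1)/(M-1)}$.

Fix a minimizer $y$ and put $a_T=q_T\sqrt{y^T/\Phi(y)}$. By Lagrange multipliers, $y_i\partial_i\Phi$ does not depend on $i$. Hence

$$\sum_Ta_T^2=1,\qquad\sum_{T\ni i}a_T^2=c/M\quad\text{for every }i.$$

Let $R(z)=\sum_Ta_Tz^T$, and let $|\cdot|_2$ denote the Euclidean norm of the coefficients. For $z$ uniform on the complex torus,

$$|R^2|_2^2=\mathbb E|R(z)|^4\ge\big(\mathbb E|R(z)|^2\big)^2=1.$$

The part of $R^2$ divisible by $z_i^2$ is $z_i^2(\partial_iR)^2$. Each monomial of $(\partial_iR)^2$ arises from at most $4^c$ ordered pairs of monomials of $\partial_iR$. By Cauchy–Schwarz,

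$$|(\partial_iR)^2|_2^2\le4^c|\partial_iR|_2^4=4^c(c/M)^2.$$

Summing over $i$, the non-multilinear monomials contribute at most $4^cc^2/M=1/2$ to $|R^2|_2^2$. So some multilinear coefficient of $R^2$ has absolute value at least $M^{-c}/2$.

The coefficient of $z^U$ in $R^2$ is $r_U\sqrt{y^U}/\Phi(y)$. Since $y^T\le\Phi(y)$ for every $T$, we have $\sqrt{y^U}\le\Phi(y)$. The lemma follows. ∎

**Lemma 3.3.** *Let $A$ be a nonzero real $d$-dimensional array with at most $N$ nonzero entries, where $N\ge4$. Let*

$$Z=\sum_{i_1,\dots,i_d}A_{i_1\dots i_d}\,\xi^{(1)}_{i_1}\cdots\xi^{(d)}_{i_d},$$

*where the $\xi^{(s)}_i$ are independent standard Cauchy variables. For $\delta>0$ and $D\ge1$,*

$$\Pr\big[|Z|\le\delta|A|_1\big]\le2^{d/2}\delta^{1/2},\qquad\Pr\big[|Z|\ge D|A|_1\big]\le2(\log N)^dD^{-1/2}.$$

*Proof.* Recall that $\sum_it_i\xi_i$ has the law of $\xi\sum_i|t_i|$, and that $\mathbb E|\xi|^p=1/\cos(\pi p/2)$ for $|p|<1$.

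We show by induction on $d$ that $\mathbb E|Z|^{-1/2}\le2^{d/2}|A|_1^{-1/2}$. The case $d=0$ is trivial. For $d\ge1$, write $Z=\sum_i\xi^{(1)}_iZ_i$, where $Z_i$ comes from the $i$-th slice $A_i$ and zero slices are omitted. Put $w_i=|A_i|_1/|A|_1$. By convexity of $t\mapsto t^{-1/2}$ and the induction hypothesis,

$$\mathbb E|Z|^{-1/2}=\sqrt2\,\mathbb E\Big(\sum_i|Z_i|\Big)^{-1/2}\le\sqrt2\sum_iw_i\,\mathbb E\big(|Z_i|/w_i\big)^{-1/2}\le2^{d/2}|A|_1^{-1/2}.$$

Markov's inequality gives the first bound.

For the second, take $p=1-1/\log N\in[1/2,1)$. Then $\mathbb E|\xi|^p\le1/(1-p)=\log N$. By subadditivity of $t\mapsto t^p$ and Hölder's inequality,

$$\mathbb E|Z|^p\le(\log N)^d\sum|A_{i_1\dots i_d}|^p\le(\log N)^dN^{1-p}|A|_1^p=2(\log N)^d|A|_1^p.$$

Apply Markov's inequality again, using $D^{-p}\le D^{-1/2}$. ∎

*Proof of Proposition 3.1.* Assume $P\neq0$. Homogenizing with one new variable changes neither $|P|_1$ nor $|P^2|_1$, so assume that $P$ is homogeneous of degree $c$.

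Take independent vectors $\xi^{(1)},\dots,\xi^{(M)}$ with independent standard Cauchy entries, and set

$$Q(z)=P\big(z_1\xi^{(1)}+\dots+z_M\xi^{(M)}\big).$$

Let $q_T$ be the coefficient of $z^T$ in $Q$. The coefficient of $z^U$ in $Q^2$ is then $r_U=\sum_{T\subset U}q_Tq_{U\setminus T}$.

Each $q_T$ has the form in Lemma 3.3, with the array $(\partial_{i_1}\cdots\partial_{i_c}P)$, whose norm is $c!\,|P|_1$. Each $r_U$ also has that form, with the array of order-$2c$ derivatives of $P^2$. That array has norm $(2c)!\,|P^2|_1$ and at most $N=(2c)!\,k^2$ nonzero entries.

Put

$$\delta=2^{-c}(3M^c)^{-2},\qquad D=\big(6M^{2c}(\log N)^{2c}\big)^2.$$

By Lemma 3.3 and a union bound, with probability at least $1/3$ we have

$$|q_T|\ge\delta\,c!\,|P|_1\ \text{ for all }T,\qquad|r_U|\le D\,(2c)!\,|P^2|_1\ \text{ for all }U.$$

Lemma 3.2, after rescaling, gives $D(2c)!\,|P^2|_1\ge(\delta\,c!\,|P|_1)^2M^{-c}/2$. We may therefore take $\lambda=\delta^2/(2\cdot4^cM^cD)$. The claimed estimate follows from $\log M=O(c)$ and $\log\log N=O(\log(2c)+\log\log k)$. ∎

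## 4. A sum confines its summands to a small subspace

From now on, $\mu$ is a probability distribution on $G$ with support $S$, where $|S|\le k$. Let $\alpha_1,\alpha_2,\dots$ be independent samples from $\mu$, and put

$$\sigma_j=\alpha_1+\dots+\alpha_j,\qquad h(j)=H(\alpha_1\mid\sigma_j)\in[0,\ell].$$

For $j\ge2$ we have $H(\alpha_1\mid\sigma_j,\alpha_2)=h(j-1)$. In particular, $h$ is nondecreasing.

**Proposition 4.1.** *For $0<\eta\le1/2$ there is $K$ with $1\le K\le(2^{\sqrt\ell}/\eta)^{O(1)}$ such that the following holds for every $N\ge1$. There is a map $t\mapsto Y(t)$ from $G$ to subspaces of dimension at most $KN$ with*

$$\Pr[\alpha_1\notin Y(\sigma_N)]\le\eta.$$

The edge-isoperimetric inequality [Har] implies the following. If $T\subseteq G$ is linearly independent and $U\subseteq G$ is nonempty, then at most $|U|\log|U|$ pairs $(x,a)\in G\times T$ satisfy $x,x+a\in U$. We need a weighted form.

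**Lemma 4.2.** *Let $T\subseteq G$ be linearly independent, and let $u,v$ be probability distributions supported in $V\subseteq G$. Then*

$$\sum_{a\in T}\sum_x\min\big(u(x),v(x+a)\big)\le2\log|V|.$$

*Proof.* For $t\ge0$, put $U_t=\{x:u(x)+v(x)>t\}\subseteq V$. The left side is at most

$$\int_0^\infty\#\{(x,a)\in G\times T:x,x+a\in U_t\}\,dt\le\log|V|\int_0^\infty|U_t|\,dt=2\log|V|.\qquad∎$$

Write $\alpha=\alpha_1$. For a random variable $Z$, let $p[Z]$ be the conditional probability, given $Z$, of the value that $\alpha$ actually takes. That is, $p[Z]$ is $\Pr[\alpha=a\mid Z=z]$ evaluated at $(a,z)=(\alpha,Z)$.

**Lemma 4.3.** *Let $\alpha,X,X'$ be independent $G$-valued random variables, and put $\tau=\alpha+X+X'$. Let $V$ contain the supports of $X$ and of $\alpha+X$. For $B\ge1$, let $\mathcal G$ be the event*

$$p[\alpha+X]\le B\,p[\tau]\quad\text{and}\quad p[\alpha+X']\le B\,p[\tau].$$

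*For every $\varepsilon>0$ there is a map $t\mapsto Y(t)$ to subspaces of dimension at most $2B\log|V|/\varepsilon$ with $\Pr[\mathcal G\text{ and }\alpha\notin Y(\tau)]\le\varepsilon$.*

*Proof.* Fix $t$ in the support of $\tau$; for other $t$, put $Y(t)=\{0\}$. Let $\pi$, $u$, $v$ be the laws of $\alpha$, $X$, $\alpha+X$ given $\tau=t$.

Consider values $(\alpha,X)=(a,x)$ that have positive probability given $\tau=t$. They determine $X'$, and hence whether $\mathcal G$ holds. Bayes' rule and independence give two expressions:

$$\Pr[X=x\mid\alpha=a,\tau=t]=u(x)\,\frac{\Pr[\alpha=a\mid\alpha+X'=t+x]}{\pi(a)}=v(x+a)\,\frac{\Pr[\alpha=a\mid\alpha+X=x+a]}{\pi(a)}.$$

When $\mathcal G$ holds, both fractions are at most $B$. So for $a$ in the support of $\pi$,

$$\varphi(a):=\Pr[\mathcal G\mid\alpha=a,\tau=t]\le B\sum_x\min\big(u(x),v(x+a)\big).$$

Let $Y(t)$ be the span of those $a$ with $\varphi(a)\ge\varepsilon$, and choose a basis $T$ from among them. Lemma 4.2 gives $\varepsilon|T|\le2B\log|V|$. Every $a$ in the support of $\pi$ outside $Y(t)$ has $\varphi(a)<\varepsilon$, which gives the probability bound. ∎

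*Proof of Proposition 4.1.* We add independent noise at many scales, and show that the event of Lemma 4.3 occurs at one of them. Put

$$\varepsilon=\eta/3,\qquad s=\big\lceil\sqrt{\log(k/\varepsilon)}\,\big\rceil,\qquad B=2^s,\qquad R=\big\lceil2^{2s+3}(s+1)\ell/\varepsilon^2\big\rceil.$$

Note that $B^s\ge k/\varepsilon$.

For fixed $j\ge0$, the intervals $[2^jrN+1,\,2^jrN+N]$ with $r\in[R]$ are disjoint. Since $h$ is nondecreasing with values in $[0,\ell]$, its increments over these intervals sum to at most $\ell$. Summing over $0\le j\le s$ and averaging over $r$, we find $r\in[R]$ with

$$h(2^jrN+N)-h(2^jrN+1)\le(s+1)\ell/R\qquad\text{for all }0\le j\le s. \tag{2}$$

Take a complete binary tree of depth $s$. Give each leaf an independent sum of $rN$ fresh samples from $\mu$. For a node $w$, let $U_w$ be the sum over the leaves below it. Put

$$Z=\alpha_2+\dots+\alpha_N,\qquad p_w=p[\sigma_N+U_w],\qquad p'_w=p[\alpha+U_w].$$

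*Two exceptional events.* Fix a node $w$ at height $j$. Let $\pi$ be the law of $\alpha$ given $\sigma_N+U_w$. Let $\pi'$ be its law given $(\alpha+U_w,Z)$, which equals its law given $\alpha+U_w$. We have

$$\pi'\{a:\pi'(a)>2\pi(a)\}\le2\sum_a\big(\pi'(a)-\pi(a)\big)_+=\|\pi'-\pi\|_1.$$

The two conditional entropies of $\alpha$ are $h(2^jrN+N)$ and $h(2^jrN+1)$. By (1) and (2),

$$\Pr[p'_w>2p_w]\le\sqrt{2(s+1)\ell/R}\le\varepsilon2^{-s-1}.$$

There are fewer than $2^{s+1}$ nodes, so with probability at least $1-\varepsilon$ we have $p'_w\le2p_w$ for all $w$. Also, since $\alpha$ takes at most $k$ values, $p_{\rm root}>\varepsilon/k$ with probability at least $1-\varepsilon$.

*Finding a good node.* Suppose both conclusions hold. If every internal node $w$ had a child $w'$ with $p_{w'}>Bp_w$, some leaf $w''$ would have $p_{w''}>B^s\varepsilon/k\ge1$, which is impossible. So some internal node $w$, with children $w_0$ and $w_1$, satisfies

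$$p_{w_0}\le Bp_w,\qquad p'_{w_1}\le2p_{w_1}\le2Bp_w.$$

This implies the event $\mathcal G$ of Lemma 4.3, with parameter $2B$, for

$$X=Z+U_{w_0},\qquad X'=U_{w_1},\qquad\tau=\sigma_N+U_w.$$

*The subspace.* Apply Lemma 4.3 in this way at every internal node $w$, with error $\varepsilon2^{-s}$, to obtain maps $Y_w$. Both $X$ and $\alpha+X$ are sums of at most $2^sRN$ samples, so we may take $\log|V|\le2^{s+1}RN\ell$. Hence each $Y_w$ has dimension at most $2^{3s+3}RN\ell/\varepsilon$.

With probability at least $1-3\varepsilon$,

$$\alpha\in\sum_wY_w(\sigma_N+U_w).$$

The $U_w$ are independent of $(\alpha_1,\dots,\alpha_N)$. Fix values for them that preserve this probability bound. The resulting subspace depends only on $\sigma_N$ and has dimension at most $KN$, where $K=2^{4s+3}R\ell/\varepsilon$. Since $2^s\le2\cdot2^{\sqrt\ell}/\varepsilon$, this $K$ has the claimed size. ∎

## 5. Coordinates of low degree

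Fix $m\ge2$. For $t$ in the support of $\sigma_m$, put

$$\nu_t(a)=\Pr[\alpha_1=a\mid\sigma_m=t].$$

Subspaces $Y_1,\dots,Y_m$ are *independent modulo $W_0$* if their images in $G/W_0$ form a direct sum. In that case, each $a\in W_0+Y_1+\dots+Y_m$ has unique *components* $a_i\in(Y_i+W_0)/W_0$.

**Proposition 5.1.** *Let $c\ge1$ be an integer and let $0<\eta\le1/2$. There are an integer $q$, a fixed subspace $W_0$, and a random map $\omega$ from $S$ to subspaces of dimension at most $q$, with*

$$q,\ \dim W_0\le\big(m\,2^{\sqrt\ell}\,k^{1/c}/\eta\big)^{O(1)},$$

*that have the following property. Let $\omega_1,\dots,\omega_m$ be independent copies of $\omega$, independent of the $\alpha_i$, and put $Y_i=\omega_i(\alpha_i)$. Then:*

*(a) $\mathbb E\,\nu_{\sigma_m}\big(S\setminus(Y_1+\dots+Y_m)\big)\le3\eta$.*

*(b) With probability at least $1-2\eta$, the $Y_i$ are independent modulo $W_0$ and every element of $S\cap(W_0+Y_1+\dots+Y_m)$ has at most $c$ nonzero components.*

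*Proof.* **Step 1: the map $\omega$.** Take $K$ from Proposition 4.1, and put

$$N=\lceil Km^4/\eta^2\rceil,\qquad q=\lceil KN/\eta\rceil.$$

Independently of $\alpha_1,\dots,\alpha_N$, choose independent uniform $m$-subsets $I_0,\dots,I_q$ of $[N]$. Write $\sigma(I)=\sum_{i\in I}\alpha_i$. Given all these choices, draw $\gamma_j$ from $\nu_{\sigma(I_j)}$, independently for $0\le j\le q$.

The pair $(\gamma_0,\sigma(I_0))$ has the law of $(\alpha_1,\sigma_m)$, and it is independent of the sum of the other $N-m$ samples. So $(\gamma_0,\sigma_N)$ has the law of $(\alpha_1,\sigma_N)$. With $Y=Y(\sigma_N)$ from Proposition 4.1, we get $\Pr[\gamma_0\notin Y]\le\eta$.

Given $\alpha_1,\dots,\alpha_N$, the subspace $Y$ is fixed and the $\gamma_j$ are independent and identically distributed. At most $\dim Y$ of the $\gamma_j$ can lie in $Y$ but outside the span of the others, since such vectors are linearly independent. By symmetry,

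$$\Pr[\gamma_0\notin\mathrm{span}(\gamma_1,\dots,\gamma_q)]\le\eta+\frac{KN}{q+1}\le2\eta.$$

The probability that $|I_j\cap I_0|\ge2$ for some $j\ge1$ is at most

$$q\binom m2\Big(\frac mN\Big)^2\le\frac{Km^4}{\eta N}\le\eta.$$

Hence, with probability at least $1-3\eta$,

$$\gamma_0\in\mathrm{span}\{\gamma_j:j\ge1,\ |I_j\cap I_0|\le1\}. \tag{3}$$

Fix the sets $I_j$ and the values $\alpha_i$ for $i\notin I_0$ so that (3) still has probability at least $1-3\eta$. Relabel so that $I_0=[m]$. The vectors $t_j=\sigma(I_j\setminus[m])$ are now constants.

For $b\in S$, define $\omega(b)$ to be the span of the following independent samples:

- one sample from $\nu_{t_j}$ for each $j\ge1$ with $I_j\cap[m]=\emptyset$;
- one sample from $\nu_{t_j+b}$ for each $j\ge1$ with $|I_j\cap[m]|=1$.

Then $\dim\omega(b)\le q$. We can couple the $\gamma_j$ in (3) with samples defining the $Y_i=\omega_i(\alpha_i)$. If $I_j\cap[m]=\emptyset$, use the $j$-th sample defining $Y_1$. If $I_j\cap[m]=\{i\}$, use the $j$-th sample defining $Y_i$. Under this coupling, (3) implies $\gamma_0\in Y_1+\dots+Y_m$. Given all the $\alpha_i$ and $\omega_i$, the vector $\gamma_0$ has law $\nu_{\sigma_m}$. This proves (a).

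**Step 2: the subspace $W_0$.** Extend $Y_1,\dots,Y_m$ to an infinite sequence of independent, identically distributed subspaces. Put $m'=m\lceil(k/\eta)^{1/c}\rceil$ and

$$d_j=\mathbb E\big[\dim(Y_1+\dots+Y_{j+1})-\dim(Y_1+\dots+Y_j)\big]\qquad(j\ge0).$$

The sequence $d_j$ is nonincreasing and lies in $[0,q]$. Among the first $\lceil qm'/\eta\rceil$ multiples $j=0,m',2m',\dots$, some $j$ therefore has $d_j-d_{j+m'}\le\eta/m'$.

Let $W'=Y_1+\dots+Y_j$, so that $\dim W'\le q^2m'^2/\eta$. Consider the nonnegative integer

$$\sum_{i=1}^{m'}\dim\frac{Y_{j+i}+W'}{W'}-\dim\frac{Y_{j+1}+\dots+Y_{j+m'}+W'}{W'}.$$

It vanishes exactly when these $m'$ subspaces are independent modulo $W'$. Its expectation is $\sum_{i=0}^{m'-1}(d_j-d_{j+i})\le\eta$. So we can fix a value $W_0$ of $W'$ such that $m'$ fresh copies, which we again call $Y_1,\dots,Y_{m'}$, are independent modulo $W_0$ with probability at least $1-\eta$.

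**Step 3: the degree bound.** Fix $Y_1,\dots,Y_{m'}$ that are independent modulo $W_0$, and choose a uniform $m$-subset $I$ of $[m']$.

Suppose $a\in S\cap(W_0+Y_1+\dots+Y_{m'})$ has more than $c$ nonzero components. It lies in $W_0+\sum_{i\in I}Y_i$ only if $I$ contains the indices of all these components. This has probability at most $(m/m')^c\le\eta/k$. By a union bound over $S$, no such $a$ lies in $W_0+\sum_{i\in I}Y_i$, except with probability $\eta$.

The $Y_i$ are exchangeable, so the same overall probability bound holds with $I=[m]$. Together with Step 2, this proves (b). The bounds on $q$ and $\dim W_0$ follow from the definitions. ∎

## 6. Proof of Theorem 3

Assume $g\ne0$ and normalize $\|g\|=1$. Put $\mu(a)=|\hat g(a)|$, and let $\epsilon(a)$ be the sign of $\hat g(a)$. Choose

$$c=\lceil\ell^{1/3}\rceil,\qquad\lambda=\lambda(c,k),\qquad\eta=\frac{\lambda}{1000},\qquad\theta=\frac\eta c,\qquad m_0=\big\lceil(100c\ell/\theta)^2\big\rceil.$$

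Since $h$ takes values in $[0,\ell]$, there is an integer $m\in(m_0,2m_0]$ with

$$h(m)-h(m-1)\le\ell/m_0\le\eta^2/2. \tag{4}$$

Apply Proposition 5.1 with these $m,c,\eta$, obtaining $q$, $W_0$ and $Y_i=\omega_i(\alpha_i)$.

Each of $1/\eta$, $m$ and $k^{1/c}$ is at most $2^{O(\ell^{2/3})}$. Hence so are $q$ and $\dim W_0$. Choose the absolute constant $C$ large enough that

$$\Delta\ge1/\eta,\qquad\Delta\ge\dim W_0+mq.$$

The hypothesis then gives $\|g^2\|\le\eta$.

Write $\nu=\nu_{\sigma_m}$, and define the random function

$$F=\sum_{a\in S}\nu(a)\epsilon(a)\chi_a,\qquad\text{so that }\|F\|=1.$$

### Step 1: the square of $F$ is small

Let $\nu^{(2)}$ be the law of $(\alpha_1,\alpha_2)$ given $\sigma_m$. Put

$$\Psi=\sum_{a,b}\nu^{(2)}(a,b)\,\epsilon(a)\epsilon(b)\,\chi_{a+b}.$$

When $\sigma_m=t$, Bayes' rule gives

$$\widehat\Psi(w)=\widehat{g^2}(w)\,\frac{\Pr[\alpha_3+\dots+\alpha_m=t+w]}{\Pr[\sigma_m=t]}.$$

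Taking absolute values, averaging over $t$ and summing over $w$, we get $\mathbb E\|\Psi\|\le\|g^2\|\le\eta$.

Next apply (1) with $A=\alpha_1$, $Z=\sigma_m$ and $Z'=(\sigma_m,\alpha_2)$. By (4),

$$\mathbb E\|F^2-\Psi\|\le\mathbb E\|\nu\otimes\nu-\nu^{(2)}\|_1\le\sqrt{2(h(m)-h(m-1))}\le\eta.$$

Therefore

$$\mathbb E\|F^2\|\le2\eta. \tag{5}$$

### Step 2: $F$ cancels modulo a small subspace

Let $L=W_0+Y_1+\dots+Y_m$. If the event in Proposition 5.1(b) holds, put $\Gamma=S\cap L$. Otherwise put $\Gamma=\emptyset$. Let $e=\nu(S\setminus\Gamma)$. By Proposition 5.1,

$$\mathbb E\,e\le5\eta. \tag{6}$$

Define

$$\rho_i=\nu\{a\in\Gamma:a_i\ne0\},\qquad J=\{i\in[m]:\rho_i>\theta\},\qquad W=W_0+\sum_{i\in J}Y_i.$$

Each element of $\Gamma$ has at most $c$ nonzero components, so $\sum_i\rho_i\le c$. It follows that

$$|J|\le c/\theta,\qquad\sum_{i\notin J}\rho_i^2\le c\theta=\eta,\qquad\dim W\le\Delta.$$

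We claim that

$$\|F\|_W\le e+\sqrt{\big(\|F^2\|+2e+2\eta\big)/\lambda}. \tag{7}$$

If $\Gamma=\emptyset$, then $e=1$ and the claim is trivial. Otherwise, let $F_0$ be the part of $F$ supported on $\Gamma$. Then $\|F-F_0\|=e$, and so $\|F_0^2\|\le\|F^2\|+2e$.

Introduce a formal variable $X_{i,y}$ for each $i\notin J$ and each nonzero $y\in(Y_i+W_0)/W_0$. For $a\in L$, define the monomial

$$X^a=\prod_{i\notin J,\ a_i\ne0}X_{i,a_i}.$$

Since the $Y_i$ are independent modulo $W_0$, we have $X^a=X^b$ exactly when $a+b\in W$.

Fix $x\in G$. For a function $\phi$ with Fourier support in $L$, define the polynomial

$$\mathcal P(\phi)=\sum_{a\in L}\hat\phi(a)\chi_a(x)X^a.$$

Then $|\mathcal P(\phi)|_1=\|\phi\|_{W,x}$. The polynomial $P=\mathcal P(F_0)$ has degree at most $c$ and at most $k$ monomials.

We have $X^aX^b=X^{a+b}$ unless some $i\notin J$ has both $a_i\ne0$ and $b_i\ne0$. These exceptional pairs in $\Gamma\times\Gamma$ have total $\nu\otimes\nu$-mass at most $\sum_{i\notin J}\rho_i^2\le\eta$. Hence $|P^2-\mathcal P(F_0^2)|_1\le2\eta$.

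Proposition 3.1 now gives

$$\lambda\|F_0\|_{W,x}^2=\lambda|P|_1^2\le|P^2|_1\le\|F_0^2\|+2\eta\le\|F^2\|+2e+2\eta.$$

This holds for every $x$, which proves (7).

By (5), (6), (7) and Jensen's inequality,

$$\mathbb E\|F\|_W\le5\eta+\sqrt{14\eta/\lambda}<\tfrac14. \tag{8}$$

### Step 3: passing from $F$ to $g$

The subspace $W$ depends on the samples, but it carries little information about $F$. Put

$$\Omega=(\omega_1,\dots,\omega_m),\qquad\Lambda=\big(J,(\alpha_i)_{i\in J}\big),\qquad\Theta=(\Omega,\Lambda).$$

Then $W$ is a function of $\Theta$. The variable $\Lambda$ takes at most $(mk+1)^{c/\theta}$ values. Since $\log(mk+1)\le3\ell\sqrt m$ and $m>m_0$,

$$\frac{H(\Lambda)}m\le\frac{3c\ell}{\theta\sqrt m}\le\frac3{100}.$$

Draw $\beta=(\beta_1,\dots,\beta_m)$ from the law of $(\alpha_1,\dots,\alpha_m)$ given $\sigma_m$, conditionally independently of everything else. Unconditionally, the $\beta_i$ are independent samples from $\mu$, and $\beta$ is independent of $\Omega$. Given all the $\alpha_i$ and $\omega_i$, each $\beta_i$ has law $\nu$. So, given $\Theta$, each $\beta_i$ has law

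$$\bar\nu=\mathbb E[\nu\mid\Theta].$$

Independence of the $\beta_i$ gives

$$m\,I(\beta_1;\Theta)=\sum_iI(\beta_i;\Theta)\le I(\beta;\Theta)=I(\beta;\Lambda\mid\Omega)\le H(\Lambda).$$

By (1), $\mathbb E\|\bar\nu-\mu\|_1\le\sqrt{6/100}<\frac14$.

Finally, $\mathbb E[F\mid\Theta]=\sum_a\bar\nu(a)\epsilon(a)\chi_a$, whose distance from $g$ in spectral norm is $\|\bar\nu-\mu\|_1$. Given $\Theta$, the seminorm $\|\cdot\|_W$ is fixed. By convexity,

$$\|g\|_W\le\|\bar\nu-\mu\|_1+\mathbb E\big[\|F\|_W\mid\Theta\big].$$

Taking expectations and using (8), we get $\mathbb E\|g\|_W<\frac12$. Some outcome therefore gives a subspace $W$ with $\dim W\le\Delta$ and $\|g\|_W\le\frac12$. This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎
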